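\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{Oquestion}{Open question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}^n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\numberwithin{equation}{section}

\begin{document}

\title{\sc On the regularity of stationary varifolds at a crossing of two hyperplanes in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a stationary integral varifold of codimension one which has, at some point, a tangent cone made of two distinct hyperplanes of multiplicity one. We prove that near this point it is the sum of two smooth minimal hypersurfaces. The result holds in every dimension. It holds for every angle if the varifold is a cycle modulo two, and for every angle other than $\pi/3$ otherwise. Neither stability nor the absence of gaps in the singular set is assumed. We deduce the uniqueness of such tangent cones, a case of the isolated singularity conjecture, and a structure theorem for Allen--Cahn limit interfaces of density less than three. Some open questions are collected at the end.
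\end{abstract}

\tableofcontents

\section{The second density level and the main results}

This paper concerns the singularities of stationary integral $n$-varifolds $V$ in $\R^{n+1}$, $n\ge2$. The monotonicity formula provides a density $\Theta(V,z)$ and tangent cones at every point. Points of density one are regular \cite{Al}.

In \cite{Fa}, A. Farina sorts the entire solutions of the Allen--Cahn equation by their density at infinity. He identifies the cones of lowest density by means of the parity of the multiplicity, which forbids triple junctions. In $\R^3$ this leaves no density between one and two, and at density two it leaves only a double plane or two distinct planes \cite[Sections 4 and 5]{Fa}. We apply this reasoning at all small scales around a singular point, in order to answer a question which \cite{Fa} does not consider.

\medskip
\noindent{\bf Question.} {\it Suppose that a tangent cone to $V$ at $z$ is the sum of two distinct hyperplanes. Is this tangent cone unique? Is $V$, near $z$, the sum of two smooth hypersurfaces?}
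\medskip

The obstacle is well known. A crossing can be replaced by a row of small handles, as in Scherk's singly periodic surface, and such handles might accumulate at $z$. The regularity theorems recalled below all contain a hypothesis which excludes them. We do not know of an earlier answer without such a hypothesis, even for $n=2$.

\medskip
Let $\CC=|\Pi_+|+|\Pi_-|$, where the hyperplanes $\Pi_\pm$ pass through $0$ and make an angle $\theta\in(0,\pi/2]$. We call $V$ a {\it cycle mod $2$} if its associated flat chain modulo two has no boundary. Our assumption is
\begin{equation}\label{A}
\text{\it either $V$ is a cycle mod $2$, or $\theta\ne\pi/3$.}
\end{equation}
We say that $V$ is $\eps$-close to $\CC$ in $B_1$ if $|V(F)-\CC(F)|\le\eps$ for every $F$ compactly supported in the Grassmann bundle over $B_1$, with $|F|\le1$ and $\mathrm{Lip}\,F\le1$.

\begin{theorem}{\bf (Regularity at a crossing)}\label{main}
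There is $\eps=\eps(n,\theta)>0$ with the following property. Let $V$ be a stationary integral $n$-varifold in $B_1\subset\R^{n+1}$ which satisfies \eqref{A} and is $\eps$-close to $\CC$. Then
\begin{itemize}
\item[i)] either $\Theta(V,z)<2$ for every $z\in B_{1/2}$,
\item[ii)] or, in $B_{1/2}$, $V$ is the sum of two smooth embedded minimal hypersurfaces which meet transversally.
\end{itemize}
\end{theorem}

\begin{remark}
Small Scherk surfaces fall under i). So do the cones in $\R^4$ over Lawson's surfaces $\xi_{1,g}$ of large genus \cite{La}. These cones are singular at $0$, with density tending to $2$. Hence the number $2$ in i) cannot be lowered.
\end{remark}

\begin{corollary}\label{cor}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$, satisfying \eqref{A}.
\begin{itemize}
\item[i)] If $\CC$ is a tangent cone to $V$ at $z$, then it is the only one, and near $z$ the varifold is the sum of two smooth minimal hypersurfaces.
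\item[ii)] If $V$ is a cone with vertex $0$, sufficiently close to $\CC$, and is not the sum of two hyperplanes, then $\Theta(V,0)<2$.
\end{itemize}
\end{corollary}

\begin{theorem}{\bf (Structure Theorem below density three)}\label{structure}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$. Assume that $V$ is a cycle mod $2$ and that $\Theta(V,\cdot)<3$. Then the singular set of $V$ is the union of
\begin{itemize}
\item[i)] a relatively open, smooth $(n-1)$-manifold, along which two smooth sheets cross transversally;
\item[ii)] points at which some tangent cone is a hyperplane of multiplicity two;
\item[iii)] a set of Hausdorff dimension at most $n-3$, which is empty if $n=2$.
\end{itemize}
\end{theorem}

\begin{remark}
By \cite[Theorem 1]{HT}, the limit interface of Allen--Cahn critical points with bounded energy is a stationary integral varifold, whose multiplicity is odd exactly on the reduced boundary of the limit phase. It is therefore a cycle mod $2$, and our results apply to it without any stability assumption. In the notation of \cite{Fa}, Theorem \ref{structure} describes every blow-down of a solution with $L_u<3\ell_{min}$.
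\end{remark}

\begin{remark}
The isolated singularity conjecture of Gulliver and Lawson (see \cite{GL,MP}) predicts that a properly embedded minimal surface in a punctured ball of $\R^3$ extends smoothly across the puncture. Let $M$ be a properly embedded minimal hypersurface in $B_1\setminus\{0\}\subset\R^{n+1}$ whose varifold is stationary in $B_1$. It is a cycle mod $2$, since a flat chain of positive dimension cannot be supported at a point. By Corollary \ref{cor}, no tangent cone of $M$ at $0$ is the sum of two distinct hyperplanes. If $n=2$ and the density at $0$ is less than three, Theorem \ref{cones} shows that a non-removable singularity can only have double planes as tangent cones. We do not exclude that case.
\end{remark}

The closest earlier results are the following.
\begin{itemize}
\item L. Simon \cite{Si} proved regularity near a union of half-hyperplanes under a no-gap hypothesis: points of density at least that of the cone must be present near every point of the axis. This is automatic for triple junctions, but not for $\CC$. See also \cite{CES}. Theorem \ref{main} requires a single such point.
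\item N. Wickramasekera \cite{Wi}, and P. Minter and Wickramasekera \cite{MiW}, obtained regularity near crossings for classes of stable hypersurfaces.
\item S. Becker-Kahn \cite{BK} treated stationary two-valued Lipschitz graphs. Becker-Kahn, Minter and Wickramasekera \cite{BMW} treated varifolds near a double plane under a topological hypothesis.
\item Y. Bi \cite{Bi} recently proved that a connected, properly embedded minimal surface in $\R^3$ with density two at infinity is a catenoid or a Scherk surface. The case of infinite symmetry is due to W. Meeks and M. Wolf \cite{MW}. These are global results on smooth surfaces, whereas ours is local and allows singularities and any dimension.
\end{itemize}

Let us explain the mechanism, at a formal level. Let $N_y$ be the component of the normal along the axis of $\CC$. Parity shows that $\int|N_y|^2$ detects every handle. If $N_y\otimes N_y$ concentrates on the axis as a measure $P$, then the tensor $(\operatorname{tr}P)I+P$ is divergence free. For Scherk's surface this is the classical conservation of the flux along the axis. It follows that the mass of $P$ in a ball of radius $r$ cannot decay faster than $r^n$, unless $P=0$. At a point of density two it does decay faster. To obtain exact vanishing, we compare $V$ with curved pairs of minimal graphs and run a superlinear iteration.

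Section \ref{sec:approx} adapts the Lipschitz approximation of Allard and Almgren \cite{Al,Alm}. Inequality \eqref{simon} is a version of \cite[Lemma 3.4]{Si}. The joint use of inner and outer variations in \eqref{system} is familiar from the theory of multivalued graphs \cite{Alm,HS}. The final iteration is of De Giorgi type.

We use Allard's compactness and regularity theorems \cite{Al}. We also use White's theorem \cite{Wh}: a limit of stationary integral varifolds which are cycles mod $2$, with locally bounded masses, is a cycle mod $2$. Thus \eqref{A} passes to limits.

\section{Approximation by two Lipschitz graphs}\label{sec:approx}

We write $z=(x,y)\in\R^2\times\R^{n-1}$, and we take
$$\Pi_\pm=\{x_2=\pm px_1\},\qquad p=\tan(\theta/2)\le1,$$
with unit normals $\nu_\pm$. Set $\pi(z)=w=(x_1,y)\in\R^n$. Balls of $\R^n$ are denoted by $D_t(w)$, and $Q_r=\{|x_1|<r,\ |y|<r\}\subset\R^n$. For a measure $m$ on $\R^{n+1}$ and $U\subset\R^n$, we write $m(U)$ for $m(\pi^{-1}U)$, and likewise for integrals.

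The unit normal of a tangent plane is $N$, its $y$-component is $N_y$, and its {\it tilt} is
$$T(N)=\min_\pm|N\wedge\nu_\pm|.$$

Until the last proofs of Section \ref{sec:end} we assume the following. The varifold $V$ is stationary and integral in $D_{20}\times\R$, has bounded support, and satisfies \eqref{A} and $\Theta(V,0)\ge2$. Moreover, $V$ is as close to $\CC$ as we need, and $o(1)$ denotes a quantity which tends to zero with their distance. By monotonicity we may assume that
\begin{equation}\label{mass}
\|V\|(B_s(z))\le\tfrac94\,\omega_ns^n\qquad\text{for }\pi(z)\in D_{10},\ s\le5.
\end{equation}
The constants $C,c$ depend only on $n$, $\theta$ and on parameters already fixed.

\begin{theorem}{\bf (Two-sheeted approximation)}\label{approx}
Given $\lambda\in(0,1/10)$, there are $\eta,\kappa>0$ with the following property. Let $\beta$ be the restriction of $\|V\|$ to $\{T>\eta\}$. There are functions $F_\pm:\R^n\to\R$ with graphs $\Gamma_\pm$, and compact sets $G_\pm\subset\Gamma_\pm$, such that $V=|G_+|+|G_-|$ on $G_+\cup G_-$ and the measure
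$$e=\|V\|\llcorner(G_+\cup G_-)^c+\sum_\pm\HH\llcorner(\Gamma_\pm\setminus G_\pm)\qquad\text{on }D_2\times\R$$
satisfies:
\begin{itemize}
\item[i)] $\mathrm{Lip}(F_\pm\mp px_1)\le\lambda$, and $\sup|F_\pm\mp px_1|+e(D_2)+\beta(D_{10})=o(1)$;
\item[ii)] $\beta\le e$ over $D_2$;
\item[iii)] if $w\in Q_1$, $t\le1/10$ and $\beta(D_s(w))\le\kappa s^n$ for all $s\in[t,5]$, then
$$e(D_t(w))\le C\beta(D_{5t}(w)).$$
\end{itemize}
\end{theorem}

In particular, $\mathcal E=V-|\Gamma_+|-|\Gamma_-|$ is a signed measure on the Grassmann bundle whose total variation is bounded by $e$.

\begin{proof}
A point $z$ over $\overline D_3$ is {\it good} if $\beta(B_s(z))\le\eta^2s^n$ for all $s\le1$, and {\it bad} otherwise. Almost every point at which $T>\eta$ is bad. At a good point, $\int_{B_s(z)}T^2\,d\|V\|\le C\eta^2s^n$. Theorem \ref{cyl} therefore gives the following principle.

\smallskip
$(*)$ Let $\eta\to0$ along a sequence of varifolds, good points $z$ and radii $s\le1/2$, and rescale $B_s(z)$ to $B_1$. Then a subsequence converges in $B_1$ to a finite sum of hyperplanes, each parallel to $\Pi_+$ or to $\Pi_-$.
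\smallskip

Let $\|V\|_\pm$ be the part of $\|V\|$ on which $|N\wedge\nu_\pm|<\frac14\sin\theta$, and put
$$m_\pm(z,s)=\|V\|_\pm(\overline B_s(z))/\omega_ns^n.$$
Fix $\vartheta>0$ so small that a hyperplane meeting $\overline B_\vartheta$ has area at least $\frac78\omega_n$ in $B_1$. By $(*)$, if $\eta$ is small, $z$ is good and $s\le1/2$, then
\begin{align}
m_\pm(z,s)\le\tfrac32&\ \Longrightarrow\ m_\pm(z,s')\le\tfrac32\quad\text{for }\vartheta^2s\le s'\le\vartheta s,\label{down}\\
m_\pm(z,\vartheta s)\ge\tfrac12&\ \Longrightarrow\ m_\pm(z,s)\ge\tfrac12.\label{up}
\end{align}
Indeed, in \eqref{down} at most one limit hyperplane parallel to $\Pi_\pm$, counted with multiplicity, meets $\overline B_\vartheta$. In \eqref{up} at least one does.

Since $V$ is close to $\CC$, we have $m_\pm(z,s)\le3/2$ for $s\in[\vartheta/2,1/2]$. By \eqref{down}, this bound holds for all $s\le1/2$ at good points. Let $G_\pm$ be the compact set of good points at which $m_\pm(z,s)\ge1/2$ for all $s\le1/2$. At almost every good point, one of the ratios $m_\pm(z,s)$ tends to the multiplicity as $s\to0$, and the other tends to $0$. Hence the multiplicity is one, and by \eqref{up} the point lies in exactly one of $G_\pm$. Up to a null set, $G_+\cup G_-$ is thus the set of good points of $\spt V$. This gives ii).

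Let $z,z'\in G_\pm$ with $|z-z'|=\vartheta s/2$ and $s\le1/2$. In $(*)$, exactly one limit hyperplane parallel to $\Pi_\pm$ meets $\overline B_\vartheta$. It contains the limits of $z$ and $z'$, because $m_\pm\ge1/2$ at all scales around these points. So $|(z-z')\cdot\nu_\pm|/|z-z'|$ is as small as we wish, if $\eta$ is small. The same holds when $|z-z'|\ge\vartheta/4$, since $G_\pm$ lies within $o(1)$ of $\Pi_\pm$. Extending and truncating, we obtain functions $F_\pm$ with the bounds stated in i).

Clearly $\beta(D_{10})=o(1)$. By Besicovitch's theorem and \eqref{mass}, the bad set has $\|V\|$-measure $o(1)$. Now let $w'\in D_2\setminus\pi(G_\pm)$ and $d=\operatorname{dist}(w',\pi(G_\pm))$, so that $d=o(1)$. Apply $(*)$, with $s=8d/\vartheta$, at a point of $G_\pm$ which realizes this distance. We find that the ball of radius $d/2$ centred at the point of $\Gamma_\pm$ over $w'$ has $\|V\|_\pm$-measure at least $cd^n$. This ball does not meet $G_\pm$. Therefore
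\begin{equation}\label{hole}
\text{the bad points of this ball have $\|V\|$-measure at least $cd^n$.}
\end{equation}
Besicovitch's theorem now gives $e(D_2)=o(1)$.

Assume the hypothesis of iii), with $\kappa\le5^{-n}\eta^2$. Every bad point over $D_{4t}(w)$ is the centre of a ball of radius $s<t$ and $\beta$-measure greater than $\eta^2s^n$. Hence the bad set over $D_{4t}(w)$ has measure at most $C\beta(D_{5t}(w))$.

If some $w'\in D_t(w)$ had $d\ge t$, the same estimate with $d$ in place of $t$ would contradict \eqref{hole}, for $\kappa$ small. So the balls in \eqref{hole} lie over $D_{2t}(w)$. One more use of Besicovitch's theorem proves iii).
\end{proof}

\section{Comparison with a pair of minimal graphs}

The two sheets are not known to be stationary separately, but they satisfy an elliptic system. For $q\in\R^n$ set
$$W(q)=\sqrt{1+|q|^2},\qquad a(q)=q/W(q),\qquad b(q)=W(q)e_1-q_1a(q),$$
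and define $\A=(\A_+,\A_-)$ by
$$\A_\pm(q_+,q_-)=\tfrac12\big(a(q_+)+a(q_-)\big)\mp\tfrac1{2p}\big(b(q_+)+b(q_-)\big).$$
Test the stationarity of $V$ with the fields $\psi(w)\partial_{x_2}$ and $\psi(w)\partial_{x_1}$. With $F=(F_+,F_-)$ we obtain
\begin{equation}\label{system}
\dv\A(\nabla F)=\dv\sigma\quad\text{in }D_2,\qquad|\sigma|\le C\pi_\#e,
\end{equation}
for a matrix-valued measure $\sigma$.

At $q=\pm pe_1$ the matrix $A=Da(q)$ is positive definite and independent of the sign, and $Db(q)=\mp pA$. Hence $D\A=\operatorname{diag}(A,A)$ at $(pe_1,-pe_1)$. We fix $\lambda$ so that $\A$ is strongly monotone on the set $\{|q_\pm\mp pe_1|\le\lambda\}$. This also fixes $\eta$ and $\kappa$.

For a smooth function $k$ put $\M(k)=\dv a(\nabla k)$. Then $\dv b(\nabla k)=-\partial_1k\,\M(k)$. So for a smooth pair $h=(h_+,h_-)$ with gradients near $\pm pe_1$,
\begin{equation}\label{equiv}
\dv\A(\nabla h)=J(\nabla h)\big(\M(h_+),\M(h_-)\big),
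\end{equation}
where $J$ is a smooth invertible $2\times2$ matrix.

A {\it minimal pair} is a pair $h$ with $\M(h_\pm)=0$ and $|\nabla h_\pm\mp pe_1|\le\eps_1$. Here $\eps_1<\lambda$ is a small constant to be chosen. We set
$$u=F-h,\qquad\mu_h=e+\sum_\pm|\nabla u_\pm|^2\,\HH\llcorner\Gamma_\pm.$$
The map
$$\Phi_h(z)=(\tilde x,y),\qquad\tilde x_1=\frac{h_+-h_-}{2p},\qquad\tilde x_2=x_2-\frac{h_++h_-}2,$$
sends the graphs of $h_\pm$ into $\Pi_\pm$. Let $N_h$ be the projection of $N$ onto the tangent space of the level set of $\tilde x$. Let $T_h$ be defined like $T$, with the normals to the graphs of $h_\pm$ over $\pi(z)$ in place of $\nu_\pm$. Then
\begin{equation}\label{tilts}
|N_h-N_y|+|T_h-T|\le C\eps_1,\qquad|N_h|\le T_h,\qquad T_h^2\,\|V\|\le C\mu_h.
\end{equation}

Subtract from \eqref{system} the equation $\dv\A(\nabla h)=0$, and test with $\zeta^2(u-\bar u)$. Here $\zeta$ is a cut-off between $D_t$ and $D_{2t}$, and $\bar u$ is the mean of $u$ on $D_{2t}$. The test function has Lipschitz constant at most $C$, so we get
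\begin{equation}\label{cacc}
\mu_h(D_t)\le Ce(D_{2t})+Ct^{-2}\int_{D_{2t}}|u|^2.
\end{equation}

The next lemma says that the axial component of the normal controls the whole excess. Here assumption \eqref{A} is essential.

\begin{lemma}\label{local}
Given $\eps_0>0$, there are $\eps_1,c,C>0$ with the following property. Let $w\in Q_1$ and $t\le1/25$, all discs being centred at $w$. Let $h$ be a minimal pair on $D_{12t}$, and assume that
\begin{equation}\label{hyp}
\mu_h(D_{12t})+t^{-2}\int_{D_{12t}}|u|^2\le ct^n,\qquad\beta(D_s)\le\kappa s^n\quad\text{for }t\le s\le5.
\end{equation}
Then:
\begin{itemize}
\item[i)] over $D_{11t}$ we have $|u|\le t$, and $\spt V$ lies within distance $t$ of $\Gamma_+\cup\Gamma_-$;
\item[ii)] if $|h_+(w)-h_-(w)|\ge100t$, then $e(D_{2t})=0$ and $\mu_h(D_t)\le Ct^{-2}\int_{D_{2t}}|u|^2$;
\item[iii)] $\displaystyle\mu_h(D_t)\le\eps_0\,\mu_h(D_{11t})+C\int_{D_{11t}}|N_h|^2\,d\|V\|+Ct^{-2}\int_{D_{2t}}|u|^2$.
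\end{itemize}
\end{lemma}

\begin{proof}
i) The function $u$ is Lipschitz and small in $L^2$. A ball $B_t(z)$ centred on $\spt V$ and disjoint from the graphs would have $e$-measure at least $\omega_nt^n$.

ii) Let $z\in\spt V$ lie over $D_{10t}$. The ball $B_t(z)$ meets only one of the graphs. If $c$ and $\eps_1$ are small, then after rescaling $V$ is close in this ball to a hyperplane of multiplicity one parallel to $\Pi_+$ or $\Pi_-$. Allard's theorem gives $T\le\eta$ at $z$. Thus $\beta(D_{10t})=0$, and we conclude by Theorem \ref{approx} iii) and \eqref{cacc}.

iii) By the same two results, it suffices to prove that for any given $\eps>0$,
\begin{equation}\label{goodl}
\beta(D_{10t})\le\eps\,\mu_h(D_{11t})+C_\eps\int_{D_{11t}}|N_h|^2\,d\|V\|.
\end{equation}
We claim that there is $\eta_1\in(0,\omega_n\eta^2/8)$ with the following property. For every $\eps'>0$ there is $\kappa_1>0$ such that
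\begin{equation}\label{claim}
\int_{B_{4s}}T^2\le4^{n+2}\eta_1s^n\ \text{ and }\int_{B_{4s}}|N_y|^2\le\kappa_1s^n\quad\Longrightarrow\quad\beta(B_s)\le\eps's^n,
\end{equation}
for concentric balls, the integrals being taken with respect to $\|V\|$.

Otherwise, rescale to $s=1$ and let $\kappa_1\to0$. If $\eta_1$ is small, Theorem \ref{cyl} shows that the limit is a sum of hyperplanes in $B_2$. Those meeting $\overline B_1$ have $T^2\le C\eta_1<\eta^2/4$. Hence $\beta(B_1)\to0$, which proves the claim.

Let $X$ be the set of points $z$ over $D_{10t}$ such that $\int_{B_s(z)}|N_h|^2>4^{-n-1}\kappa_1s^n$ for some $s\le t$. By Besicovitch's theorem and \eqref{mass},
$$\|V\|(X)\le C\kappa_1^{-1}\int_{D_{11t}}|N_h|^2\,d\|V\|.$$
For $\beta$-almost every $z\notin X$ over $D_{10t}$ we have $T_h>\eta/2$. So there is a largest $s\in(0,t]$ with $\int_{B_s(z)}T_h^2\ge\eta_1s^n$, and $s\le t/4$ by \eqref{hyp}. If $\eps_1$ is small, the maximality of $s$ and \eqref{tilts} give both hypotheses of \eqref{claim}. Therefore
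$$\beta(B_s(z))\le\frac{\eps'}{\eta_1}\int_{B_s(z)}T_h^2\,d\|V\|.$$
Summing over a Besicovitch subcover and using \eqref{tilts}, we obtain \eqref{goodl}.
\end{proof}

We fix $\eps_0$ depending only on $n$, small enough for the two absorptions made below. The constant $\eps_1$ will be decreased once more in Section \ref{sec:law}.

Suppose that \eqref{hyp} holds at every point of a set $U$ with the same $t$, and that $|h_+-h_-|\le C$ on $U$. Let $U^+$ be the $2t$-neighbourhood of $U$. By i), $|\tilde x|\le C(|h_+-h_-|+t)$ on $\spt\mu_h$ over $U$. So ii) and a covering give
\begin{equation}\label{tube}
\begin{split}
\mu_h\big(U\cap\{|h_+-h_-|\ge100t\}\big)&\le Ct^{-2}\int_{U^+}|u|^2,\\
\int_U|\tilde x|\,d\mu_h&\le Ct\,\mu_h(U)+Ct^{-2}\int_{U^+}|u|^2.
\end{split}
\end{equation}

For a minimal pair on $Q_r$, $r\le1$, we define
$$\delta(h,r)^2=r^{-n}\mu_h(Q_r)+r^{-n-2}\int_{Q_r}|u|^2,$$
$$\|h\|_r=\sum_\pm\|(\nabla h_\pm)(r\,\cdot)\mp pe_1\|_{C^{3,1/2}(Q_1)}.$$
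Both quantities are invariant under dilations, as are the estimates above. In the proofs we therefore normalize $r=1$. Note that $\|h\|_s\le\|h\|_r$ for $s\le r$.

Let $\ell^0=(px_1,-px_1)$ and $\delta_0=\delta(\ell^0,1)$. By Theorem \ref{approx} and the closeness of $V$ to $\CC$, we have $\delta_0=o(1)$.

\section{Decay at a point of density two}

This is the only section in which the assumption $\Theta(V,0)\ge2$ is used directly.

\begin{theorem}{\bf (Decay towards a cone)}\label{decay}
For every $r\le1$ there is a pair $\ell_r$ of linear functions such that
$$\|\ell_r\|_r\le C\delta_0,\qquad\delta(\ell_r,r)^2\le C\delta_0^2\,r.$$
In particular, $F(0)=0$ and $e(Q_r)\le C\delta_0^2r^{n+1}$.
\end{theorem}

\begin{proof}
Let $\ell$ be a linear pair with $\|\ell\|_r\le\eps_1$. Suppose that $\delta=\delta(\ell,r)$ is small and that
\begin{equation}\label{above}
e(Q_s)\le4^{-n}\kappa s^n\qquad\text{for }r\le s\le1.
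\end{equation}
For fixed small $t$ and sufficiently small $\delta$, hypothesis \eqref{hyp} then holds at radius $tr$ at every point of $Q_{3r/4}$. For the bound on $\beta(D_s(w))$, use $\delta$ if $s\le r/4$, use \eqref{above} if $r/4\le s\le1/4$, and use $\beta(D_{10})=o(1)$ otherwise. Normalize $r=1$, and let $\|u\|$ be the norm in $L^2(Q_1)$.

\smallskip
{\it Step 1.} We prove that
\begin{equation}\label{simon}
\int_{B_{1/4}}\Big(\frac{(z\cdot N)^2}{|z|^{n+2}}+|N_\ell|^2\Big)d\|V\|\le Ct\delta^2+Ct^{-2}\|u\|^2.
\end{equation}
In this step only, let $(x,y)$ be orthonormal coordinates in which the axis of the cone $\CC_\ell$ defined by $\ell$ is $\{x=0\}$. Thus $N_\ell=N_y$.

Let $\varphi(|z|)$ be a non-increasing cut-off between $B_{1/4}$ and $B_{1/2}$. Put $H=\varphi'|x|^2/|z|$. Then
$$\dv_N(\varphi x)=\varphi\,(1+|N_y|^2)+H-\frac{\varphi'}{|z|}(x\cdot N)(z\cdot N).$$
Both $V$ and $\CC_\ell$ are stationary. With $m=\|V\|-\|\CC_\ell\|$, we deduce that
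\begin{equation}\label{radial}
\int\varphi\,dm+\int\varphi|N_y|^2d\|V\|=-\int H\,dm+\int\frac{\varphi'}{|z|}(x\cdot N)(z\cdot N)\,d\|V\|.
\end{equation}
Since $\Theta(V,0)\ge2$, the monotonicity formula gives
$$\int\varphi\,dm\ge c\int_{B_{1/4}}(z\cdot N)^2|z|^{-n-2}\,d\|V\|.$$

On the right of \eqref{radial}, the contribution of $\mathcal E$ is at most $C\int_{Q_{3/4}}|x|\,de$. Write $\Gamma_\pm$ as the normal graph of a function $v$ over the corresponding plane of $\CC_\ell$. At corresponding points, $|v|\le C|u_\pm|$ and $|\nabla v|\le C|\nabla u_\pm|$. On this graph $H$ differs from its value on the plane by $O(v^2)$, the area element is $1+O(|\nabla v|^2)$, and
$$|x\cdot N|\le C(|v|+|x||\nabla v|),\qquad|z\cdot N|\le C(|v|+|\nabla v|).$$
So the right side of \eqref{radial} is at most $C\|u\|\delta+C\int_{Q_{3/4}}|x|\,d\mu_\ell$. Now \eqref{simon} follows from \eqref{tube}.

\smallskip
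{\it Step 2.} Let $b_0=1/200$. Apply Lemma \ref{local} iii) to $D_{2b_0}(0)$, and then \eqref{simon} with $t$ small and fixed. If $\eps_0\le b_0^{n+2}/2$, we obtain, in the original scale,
\begin{equation}\label{onestep}
\delta(\ell,b_0r)^2\le b_0^2\,\delta(\ell,r)^2+Cr^{-n-2}\int_{Q_r}|F-\ell|^2.
\end{equation}
This holds whenever \eqref{above} holds and $\delta(\ell,r)$ is below a fixed constant.

\smallskip
{\it Step 3.} We claim that there is an integer $k_0$ with the following property. If $\|\ell\|_r\le\eps_1/2$, \eqref{above} holds and $\delta$ is small, then some linear pair $\ell'$ satisfies
\begin{equation}\label{improve}
|\nabla\ell'-\nabla\ell|\le C\delta,\qquad\delta(\ell',b_0^{k_0}r)^2\le b_0^{k_0}\delta^2.
\end{equation}
Consider any sequence of such configurations with $\delta\to0$, normalized to $r=1$. Along a subsequence, $u/\delta\to U$ weakly in $H^1(Q_1)$ and strongly in $L^2(Q_1)$. By \eqref{system}, $U$ solves a strongly elliptic system with constant coefficients. Hence $\|U\|_{C^2(Q_{1/2})}\le C$.

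On $G_\pm$ we have $|z\cdot N|=|u_\pm-w\cdot\nabla u_\pm|/W(\nabla F_\pm)$, and $|Q_1\setminus\pi(G_\pm)|\le\delta^2$. By \eqref{simon} and weak lower semicontinuity,
$$\int_{D_{1/10}}|U-w\cdot\nabla U|^2|w|^{-n-2}\,dw<\infty.$$
This forces $U(0)=0$.

Put $\ell'=\ell+\delta\,\nabla U(0)\cdot w$. For any fixed $k_0$, far along the sequence we have
$$s^{-n-2}\int_{Q_s}|F-\ell'|^2\le Cs^2\delta^2\qquad\text{for }s=b_0^k,\ 0\le k\le k_0,$$
with $C$ independent of $k_0$. Iterating \eqref{onestep} for $\ell'$ gives $\delta(\ell',b_0^{k_0})^2\le Ck_0b_0^{2k_0}\delta^2$. For large $k_0$ this proves the claim.

Finally, iterate \eqref{improve}, starting from $\ell^0$ and $r=1$. The changes of slope form a geometric series of sum at most $C\delta_0$. Condition \eqref{above} is preserved because $\delta_0$ is small.
\end{proof}

\section{The conservation law along the axis}\label{sec:law}

We now show that the excess on a large region is controlled by the part of $e$ near the origin, up to a superlinear error. Set $\gamma=1/(n+20)$.

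\begin{theorem}{\bf (Propagation from the origin)}\label{prop}
There are $c,C,K>0$ and $\alpha\ge2$ with the following property. Let $r\le1$, $0<\rho\le1/2$ and $0<\tau\le c$. Let $h$ be a minimal pair on $Q_r$ with $\|h\|_r\le\eps_1/2$, and put $\delta=\delta(h,r)$. Assume that $\delta^{\gamma/2}\le c\rho\tau$ and that
\begin{equation}\label{H}
\beta(D_s(w))\le\kappa s^n\qquad\text{for }w\in Q_{(1-\rho/2)r},\quad\rho r/2\le s\le5.
\end{equation}
Then there is a minimal pair $h'$ on $Q_{r'}$, $r'=(1-\rho)r$, such that $\|h'\|_{r'}\le\|h\|_r+\delta^{1/2}$ and
\begin{equation}\label{key}
\delta(h',r')^2\le C\tau^{-n-\frac12}\,r^{-n}e(Q_{K\tau r})+C(\rho\tau)^{-\alpha}\delta^{2+\gamma/2}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $r=1$ and $\delta>0$. Put $t=\delta^{\gamma/2}$ and $\varrho=\delta^\gamma$. A quantity is {\it negligible} if it is bounded by $C(\rho\tau)^{-\alpha}\delta^{2+\gamma/2}$ for some $\alpha=\alpha(n)$. All such quantities are denoted by $\mathcal R$.

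\smallskip
{\it Step 1: a better pair.} A subscript $\varrho$ denotes mollification at scale $\varrho$. On $Q_{1-\rho/4}$ set $k=h+u_\varrho$, and let $B=D\A(\nabla h)$. By \eqref{system},
$$\dv(B\nabla u)=\dv\big(\sigma+O(|\nabla u|^2)\big).$$
Moreover,
\begin{align*}
\A(\nabla k)-\A(\nabla h)&=B\nabla u_\varrho+O\big((|\nabla u|^2)_\varrho\big),\\
|B\nabla u_\varrho-(B\nabla u)_\varrho|&\le C\varrho\,|\nabla u|_\varrho.
\end{align*}
Hence $\dv\A(\nabla k)=\dv S$, where
$$\|S\|_{L^2}\le C(\varrho\delta+\varrho^{-n/2}\delta^2)\le C\delta^{1+\gamma}.$$
We also have $\|u_\varrho\|_{C^{4,1/2}}\le C\varrho^{-n/2-5}\delta$. Let $\zeta$ be a cut-off between $Q_{1-\rho/2}$ and $Q_{1-\rho/4}$. Using \eqref{equiv} for the first bound and $\M(h_\pm)=0$ for the second, we get
$$\|\zeta\M(k_\pm)\|_{H^{-1}}\le C\rho^{-1}\delta^{1+\gamma},\qquad\|\zeta\M(k_\pm)\|_{C^{2,1/2}}\le C\varrho^{-n/2-8}\delta.$$

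Extend $k_\pm$ to $\overline D_2$ so that it stays $C\eps_1$-close to an affine function in $C^{4,1/2}$. By Schauder theory and the inverse function theorem, we can solve
$$\M(h'_\pm)=(1-\zeta)\M(k_\pm)\ \text{ in }D_2,\qquad h'_\pm=k_\pm\ \text{ on }\partial D_2,$$
with $\|h'-k\|_{C^{4,1/2}}\le C\varrho^{-n/2-8}\delta$. Testing the difference of the two equations with $h'-k$ gives $\|h'-k\|_{H^1}\le C\rho^{-1}\delta^{1+\gamma}$.

Since $\gamma(n/2+8)<1/2$, the pair $h'$ is minimal on $Q_{1-\rho/2}$ and satisfies the stated bound on its norm. Recall also that $\|u-u_\varrho\|_{L^2}\le C\varrho\delta$.

From now on we write $u=F-h'$, $\mu=\mu_{h'}$ and $\Phi=\Phi_{h'}$. We have proved that
\begin{equation}\label{super}
\mu(Q_{1-\rho/2})\le C\delta^2,\qquad\|u\|_{L^2(Q_{1-\rho/2})}\le C\rho^{-1}\delta^{1+\gamma}.
\end{equation}
Together with \eqref{H}, this gives \eqref{hyp} for $h'$ at every point of $Q=Q_{1-2\rho/3}$. Put $\mathcal T=Q\cap\{|h'_+-h'_-|\le100t\}$. By \eqref{tube},
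\begin{equation}\label{negl}
\mu(Q\setminus\mathcal T)+\int_Q|\tilde x|\,d\mu+t\delta^2+t^{-2}\|u\|_{L^2}^2+\delta\|u\|_{L^2}=\mathcal R.
\end{equation}
Since $F(0)=0$, we have $|h'(0)|\le t$. So $|x_1|\le C(t+\eps_1|y|)$ on $\mathcal T$.

\smallskip
{\it Step 2: the test field.} Let $\psi(|y|)$ be non-increasing, equal to $1$ for $|y|\le1-\rho$ and to $0$ for $|y|\ge1-5\rho/6$. Define
$$\phi=(\tau^2+|y|^2)^{-\frac n2-\frac14}\psi,\qquad Y=\phi\,y,\qquad\Psi=\phi+|y||\phi'|,$$
where the prime is the derivative in $|y|$. Then $|Y|+|DY|\le C\Psi$, and $\|Y\|_{C^3}+\mathrm{Lip}\,\Psi\le C(\rho\tau)^{-\alpha}$.

For $\xi\in\R^{n-1}$ put
$$q(\xi)=\xi\cdot DY\xi+(\dv Y)|\xi|^2.$$
Since $\dv Y=(n-1)\phi+|y|\phi'$ and $\phi'\le0$, we have $q(\xi)\le(n\phi+|y|\phi')|\xi|^2$. There is $K_0=K_0(n)$ such that $|y||\phi'|\ge(n+\frac14)\phi$ for $|y|\ge K_0\tau$. Consequently
\begin{equation}\label{sign}
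q(\xi)\le\Big(-c\Psi+C\tau^{-n-\frac12}\mathbf 1_{\{|y|\le K_0\tau\}}\Big)|\xi|^2.
\end{equation}

In Steps 2 and 3 we work in the coordinates given by $\Phi$, and we write $x$ for $\tilde x$. The varifold $\tilde V=\Phi_\#V$ is stationary for a metric $g$ which is $C\eps_1$-close in $C^3$ to the Euclidean metric $g_0$. The planes $\Pi_\pm$ are minimal for both metrics. Each $\Phi(\Gamma_\pm)$ is the normal graph over $\Pi_\pm$ of a Lipschitz function $v$, with $|v|\le C|u_\pm|$ and $|\nabla v|\le C|\nabla u_\pm|$. The quantity $|N_y|$ for $\tilde V$ is comparable to $|N_{h'}|$ for $V$.

Let $\chi(|x|)$ be a cut-off between $\{|x|\le1/8\}$ and $\{|x|\le1/4\}$, and set
$$Z=\chi\,\big(Y-(\dv Y)\,x\big).$$
This field is tangent to both planes. The preimage of its support lies over $Q$, and
\begin{equation}\label{DZ}
|Z|+|DZ|\le C\Psi+C\|Y\|_{C^2}|x|.
\end{equation}
We have $\dv_NY=\dv Y-N_y\cdot DYN_y$ and $\dv_Nx=1+|N_y|^2$. The terms $\dv Y$ cancel, and we find
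\begin{equation}\label{identity}
\begin{split}
\dv_NZ={}&-\chi\,q(N_y)+\chi\,(\nabla\dv Y\cdot N_y)(x\cdot N)\\
&-(\nabla\chi\cdot N)\big(Y\cdot N_y-(\dv Y)\,x\cdot N\big)-(\dv Y)\,x\cdot\nabla\chi.
\end{split}
\end{equation}

The last three terms have negligible integrals against $\tilde V$. Indeed, they are bounded by $C\|Y\|_{C^2}|x|$, so the contribution of $\Phi_\#\mathcal E$ is negligible by \eqref{negl}. On the graphs, $|N_y|\le|\nabla v|$ and $|x\cdot N|\le C(|v|+|x||\nabla v|)$. Since $\nabla\chi$ is parallel to $x$ and vanishes for $|x|\le1/8$, the second and third terms are at most
$$C\|Y\|_{C^2}\big(v^2+|v||\nabla v|+|x||\nabla v|^2\big).$$
The fourth term has zero integral over $\Pi_\pm$, because $\int\dv Y\,dy=0$. Passing from the plane to the graph changes $|x|^2$ by $v^2$ and the area element by $O(|\nabla v|^2)$, so the error obeys the same bound.

Write $\delta_g$ and $\delta_{g_0}$ for the first variations in the two metrics. By \eqref{negl}, we have shown that
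\begin{equation}\label{flat}
\delta_{g_0}\tilde V(Z)=-\int\chi\,q(N_y)\,d\tilde V+\mathcal R.
\end{equation}

\smallskip
{\it Step 3: the effect of the metric.} Put $I=\int_Q\Psi\,d\mu$. We claim that
\begin{equation}\label{metric}
|\delta_{g_0}\tilde V(Z)|=|(\delta_g-\delta_{g_0})\tilde V(Z)|\le C\eps_1I+\mathcal R.
\end{equation}
The two first variation integrands differ by at most $C\eps_1(|Z|+|DZ|)$. By \eqref{DZ} and \eqref{negl}, this settles the contribution of $\Phi_\#\mathcal E$.

Consider now one of the graphs. Use coordinates $(\omega,\xi)\in\Pi_\pm\times\R$ and write $Z=(Z',Z'')$, so that $Z''(\omega,0)=0$. Let $L_g(\omega,\xi,P)$ be the area integrand for graphs in the metric $g$. Let $L^1_g$ be its Taylor polynomial of degree one in $(\xi,P)$ at $(0,0)$.

Since the plane is minimal, $\partial_\xi L_g(\omega,0,0)=\dv\partial_PL_g(\omega,0,0)$. Thus $L^1_g$ is a null Lagrangian, and its first variation vanishes. The same holds for $g_0$. So the difference of the two first variations of the graph is the first variation of
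$$M=(L_g-L_g^1)-(L_{g_0}-L_{g_0}^1).$$
With $Z_v(\omega)=Z(\omega,v(\omega))$, it equals
$$\int M\dv Z'_v+M_\omega\cdot Z'_v+M_\xi Z''_v+M_P\cdot\big(\nabla Z''_v-(DZ'_v)^T\nabla v\big)\,d\omega.$$
In this integral,
\begin{gather*}
|M|+|M_\omega|\le C\eps_1(v^2+|\nabla v|^2),\qquad|M_\xi|+|M_P|\le C\eps_1(|v|+|\nabla v|),\\
|Z''_v|\le\|Z\|_{C^1}|v|,\qquad|\nabla Z''_v|\le\|Z\|_{C^2}|v|+|DZ||\nabla v|.
\end{gather*}
The integral is therefore bounded by
$$C\eps_1\int(|Z|+|DZ|)|\nabla v|^2+C\|Z\|_{C^2}\int|v|(|v|+|\nabla v|).$$
Now \eqref{DZ} and \eqref{negl} prove \eqref{metric}.

\smallskip
{\it Step 4: absorption.} Combining \eqref{sign}, \eqref{flat}, \eqref{metric} and \eqref{tilts}, we obtain
$$\int\chi\Psi|N_{h'}|^2d\|V\|\le C\eps_1I+C\tau^{-n-\frac12}\mu\big(Q\cap\{|y|\le K_0\tau\}\big)+\mathcal R.$$
The set $\mathcal T\cap\{|y|\le K_0\tau\}$ is contained in $D_{C\tau}(0)$. By \eqref{negl} and \eqref{cacc} it follows that, for a suitable $K$,
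\begin{equation}\label{axial}
\int\chi\Psi|N_{h'}|^2d\|V\|\le C\eps_1I+C\tau^{-n-\frac12}e(Q_{K\tau})+\mathcal R.
\end{equation}

Choose a maximal $t$-separated set of points $w_j$ in $\mathcal T\cap\spt\Psi$. The discs $D_{11t}(w_j)$ lie in $Q$ and have overlap bounded by $C(n)$. Over them, $\chi=1$ on $\spt V$.

Multiply Lemma \ref{local} iii) at $w_j$ by $\Psi(w_j)$ and sum over $j$. Replacing $\Psi(w_j)$ by $\Psi$ inside the integrals costs at most $Ct\delta^2\,\mathrm{Lip}\,\Psi$, which is negligible. Hence
$$I\le C(n)\eps_0I+C\int\chi\Psi|N_{h'}|^2d\|V\|+\mathcal R.$$
We have chosen $\eps_0$ with $C(n)\eps_0\le1/4$. We insert \eqref{axial} and fix $\eps_1$ so small that the term $C\eps_1I$ is absorbed as well. This gives
$$I\le C\tau^{-n-\frac12}e(Q_{K\tau})+\mathcal R.$$
Since $\Psi\ge c$ on $Q_{1-\rho}$, this inequality and \eqref{super} prove \eqref{key}.
\end{proof}

\section{The absence of handles}\label{sec:end}

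For $r\le1$ define
$$\Delta(r)=\inf\{\delta(h,r)^2:\ h\text{ is a minimal pair on }Q_r,\ \|h\|_r\le\eps_1\}.$$
Then $e(Q_r)\le r^n\Delta(r)$, and $\Delta(r)\le C\delta_0^2r$ by Theorem \ref{decay}. We first turn this absolute decay into a relative one.

\begin{lemma}\label{relative}
For $s\le1/2$ we have $\Delta(s)\le Cs\,\Delta(1/2)$.
\end{lemma}

\begin{proof}
Let $h$ be almost optimal for $\Delta(r)$. By Theorem \ref{decay}, $h$ is $C\delta_0$-close to $\ell^0$ in the scale-invariant $L^2(Q_r)$ norm. Interior estimates then give $\|h\|_{3r/4}\le\eps_1/2$.

We apply Theorem \ref{prop} on $Q_{3r/4}$, with $\rho=1/3$ and a fixed $\tau$. Hypothesis \eqref{H} follows from the bounds $e(Q_s)\le C\delta_0^2s^n$ and $\beta(D_{10})=o(1)$. We obtain
$$\Delta(r/2)\le C\tau^{-1/2}\Delta(3K\tau r/4)+C\tau^{-\alpha}\Delta(r)^{1+\gamma/4}.$$
The number $\Lambda=\sup_{s\le1/2}\Delta(s)/s$ is finite. For $s\le1/4$, the last inequality with $r=2s$ yields
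$$\Delta(s)/s\le\big(C\tau^{1/2}+C\tau^{-\alpha}\delta_0^{\gamma/2}\big)\Lambda\le\Lambda/2,$$
provided that first $\tau$, and then $\delta_0$, is small. For $1/4\le s\le1/2$ we have $\Delta(s)\le C\Delta(1/2)$ by restriction. Hence $\Lambda\le C\Delta(1/2)$.
\end{proof}

\begin{theorem}\label{exact}
Under the assumptions of Section \ref{sec:approx}, we have $e(Q_{1/2})=0$, and on $Q_{1/2}$ the pair $F$ is a smooth minimal pair with $\|F\|_{1/2}=o(1)$.
\end{theorem}

\begin{proof}
Put $\rho_k=2^{-k-2}$, $r_0=1$ and $r_{k+1}=(1-\rho_k)r_k$, so that $r_k\ge1/2$. Starting from $h_0=\ell^0$, we construct minimal pairs $h_k$ on $Q_{r_k}$ such that
\begin{equation}\label{induct}
\delta_k:=\delta(h_k,r_k)\le\delta_0L^{-k},\qquad\|h_k\|_{r_k}\le\sum_{j<k}\delta_j^{1/2}.
\end{equation}
Here $L=L(n)$ is large, and $\delta_0$ is then taken small. If some $\delta_k$ vanishes there is nothing more to prove.

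Suppose that $h_0,\dots,h_k$ have been found. We check \eqref{H} for $r=r_k$ and $\rho=\rho_k$. Let $w\in Q_{r_k}$ and $s\ge2^{-k-4}$. If $s\ge1/16$, we use $\beta(D_{10})=o(1)$. Otherwise $k\ge1$, and we take the largest $j\le k-1$ with $s\le2^{-j-3}$. Then $D_s(w)\subset Q_{r_j}$ and $s\ge2^{-j-5}$. Hence $\beta(D_s(w))\le\delta_j^2\le\kappa s^n$.

Choose $\tau=\delta_k^{\gamma/(4\alpha)}$. By \eqref{induct}, the other hypotheses of Theorem \ref{prop} hold. By Lemma \ref{relative},
$$e(Q_{K\tau r_k})\le C\tau^{n+1}\Delta(1/2)\le C\tau^{n+1}\delta_k^2.$$
So Theorem \ref{prop} provides $h_{k+1}$ with
$$\delta_{k+1}^2\le C\tau^{1/2}\delta_k^2+C2^{\alpha k}\delta_k^{2+\gamma/4}\le C2^{\alpha k}\delta_k^{2+\gamma/(8\alpha)}.$$
This gives $\delta_{k+1}\le\delta_k/L$, if $L^{\gamma/(8\alpha)}\ge2^\alpha$ and $\delta_0$ is small. The induction is complete.

Since $\delta_k\to0$, we have $e(Q_{1/2})=0$ and $h_k\to F$ in $L^2(Q_{1/2})$. The $h_k$ are bounded in $C^{4,1/2}$, so $F$ is a minimal pair with the stated bound.
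\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z\in B_{3/4}$ be a point with $\Theta(V,z)\ge2$. By Allard's theorem, $z$ lies within $o(1)$ of the axis $\Pi_+\cap\Pi_-$. Also, $\spt V$ lies within $o(1)$ of $\spt\CC$ on compact subsets of $B_1$.

After translating $z$ to the origin, dilating by a fixed factor and restricting to a cylinder, we are in the setting of Section \ref{sec:approx}. By Theorem \ref{exact} there is a fixed radius $r_*>0$ such that, in $B_{r_*}(z)$, the varifold $V$ is the sum of two smooth minimal graphs which are $o(1)$-close to $\Pi_\pm$ in $C^1$.

The intersection of these graphs is $o(1)$-close to the axis and consists of points of density two. So if i) fails, we can repeat the argument a bounded number of times and cover a fixed neighbourhood of the axis in $B_{5/8}$. Allard's theorem applies in the rest of $\overline B_{1/2}$. The local sheets are distinguished by their normals, so they fit together into two hypersurfaces. This is ii).
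\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For i), we have $\Theta(V,z)=2$, and some dilation of $V$ about $z$ is $\eps$-close to $\CC$. Hence alternative ii) of Theorem \ref{main} holds.

For ii), suppose that $\Theta(V,0)\ge2$. Then $V$ is the sum of two smooth hypersurfaces near $0$. Being a cone, it is the sum of their tangent planes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By Almgren's stratification theorem \cite{Alm,Wh2}, outside a set as in iii) every point of $\spt V$ has a tangent cone of the form $W\times\R^{n-2}$, with $W$ a two-dimensional cone in $\R^3$. By Theorem \ref{cones}, this tangent cone is a hyperplane, a double hyperplane, or the sum of two distinct hyperplanes. In the first case the point is regular. In the second it is either regular or belongs to ii). In the third it belongs to i), by Corollary \ref{cor}.
\end{proof}

\appendix

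\section{Cylinders and cones of low density}

By \cite{AA}, a stationary integral $1$-varifold in a surface is a locally finite net of geodesic segments with integer multiplicities. At each vertex the outgoing unit vectors, repeated according to multiplicity, have zero sum. Their number is twice the density.

Two such vectors are opposite. Three form a triple junction, with angles $2\pi/3$. Four are the sides of a possibly degenerate rhombus, and so form two opposite pairs. The same observations underlie \cite[Section 5]{Fa}.

\begin{theorem}{\bf (Cylinders)}\label{cyl}
There is $\eta_*=\eta_*(n,\theta)>0$ with the following property. Let $W$ be a stationary integral $n$-varifold in $B_2$ which satisfies \eqref{A}. Assume that $\Theta(W,\cdot)\le9/4$, that $N_y=0$ almost everywhere, and that $\int T^2\,d\|W\|\le\eta_*$. Then in $B_1$ the varifold $W$ is a finite sum of hyperplanes.
\end{theorem}

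\begin{proof}
Testing with the fields $\varphi\,\partial_{y_i}$ shows that $\|W\|$ is invariant in the $y$-directions. So $W$ is the restriction of $W_0\times\R^{n-1}$, where $W_0$ is a net in the disc of radius $2$. At most four unit vectors issue from each vertex. It therefore suffices to exclude triple junctions from the unit disc. If $W$ is a cycle mod $2$, there are none.

Assume that $\theta\ne\pi/3$, and that there is a triple junction in the unit disc. The lines containing its edges make angles $\pi/3$ with each other. At least two of them, say $d_1$ and $d_2$, therefore have tilt at least $c(\theta)>0$.

Follow the edge parallel to $d_1$, going straight through any vertex with four vectors. If we reach a triple junction, it has an edge parallel to $d_2$, and we continue along that edge. Proceeding in this way, we obtain a path whose segments have two alternating directions, at an angle $\pi/3$. It advances steadily along their bisector, so it leaves the disc of radius $3/2$. Hence $\int T^2\,d\|W\|\ge c(n,\theta)$, which is impossible if $\eta_*$ is small.
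\end{proof}

\begin{theorem}{\bf (Cones of density less than three)}\label{cones}
Let $W\ne0$ be a stationary integral two-dimensional cone in $\R^3$ with $\Theta(W,0)<3$. Assume that $W\times\R^{n-2}$ is a cycle mod $2$. Then $W$ is a plane, a double plane, or the sum of two distinct planes.
\end{theorem}

\begin{proof}
The link of $W$ is a geodesic net in $\mathbb S^2$. The number of unit vectors at a vertex is even by parity. It is less than six, because the density of a cone is largest at its vertex. So the vectors come in opposite pairs, and the link is a sum of great circles. The number of these circles is $\Theta(W,0)$.
\end{proof}

\section{Open questions}

\begin{Oquestion}
{\it What is the structure of $V$ near a point of density two if $\theta=\pi/3$ and $V$ is not a cycle mod $2$?}

At this angle the crossing of two lines can split into two triple junctions. Theorem \ref{cyl} then fails, and our proof does not apply.
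\end{Oquestion}

\begin{Oquestion}
{\it Can an isolated singularity of an embedded minimal surface in $\R^3$ have a double plane as a tangent cone?}

This is the remaining case of the isolated singularity conjecture below density three. Our constants degenerate as $\theta\to0$.
\end{Oquestion}

\begin{Oquestion}
{\it Is there an analogue of Corollary \ref{cor} i) for three or more hyperplanes with a common axis, or in higher codimension?}

The cancellation in \eqref{identity} persists. However, nearby smooth configurations need no longer have a common axis.
\end{Oquestion}

\end{document}
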